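# The $\Phi^4_3$ field is a Markov field: cutting and gluing along arbitrary closed sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scalar field theory on a graph obeys an exact gluing formula. We prove that its normalised form survives the continuum limit and renormalisation in dimension three. If two closed sets cover spacetime, the $\Phi^4_3$ fields on them are conditionally independent given the field on their intersection. The sets need no regularity, and the coupling is arbitrary. On $\mathbb R^3$ the sets may be unbounded in the high-temperature phase, in nonzero external field, and in the $\pm$ phases. This proves Nelson's global Markov property for $\Phi^4_3$ and shows that the time-zero fields generate the physical Hilbert space.

## 1. Introduction

### 1.1 The problem and earlier results

Contreras, Kandel, Mnev and Wernli [CKMW] study scalar field theory on graphs. They prove a gluing formula for $X=X'\cup_YX''$ and interpret it by sums over paths. They ask whether this approach gives a renormalised continuum theory with cutting and gluing, including cuts with corners.

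After normalisation, gluing is the Markov property, the central axiom of Nelson's Euclidean field theory [Ne]. This property is not preserved by weak limits, because the lattice field on a cut may carry information that is invisible in the limit. For unbounded cuts it can fail even for extremal lattice Gibbs states [Ke].

The best earlier results are these.

* The free field is Markov for arbitrary sets [Ne, Rö].
* In dimension two, the global Markov property was proved in [AH, AHZ] and Segal gluing in [Pi]. The perturbative version is [KMW].
* In dimension three, Barashkov and Gunaratnam [BG] proved gluing and the Markov property for finite cylinders $[-L,L]\times\mathbb T^2$ and tori, cut along flat two-tori. They list general domains, infinite volume, and the global property needed for Nelson's reconstruction theorem as open [BG, §1.5].

We solve these three problems.

### 1.2 Results

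Let $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^3$, with $\varepsilon\le1\le L$ and $L/\varepsilon$ even. On $\Lambda$ write $\int=\varepsilon^3\sum$. Kernels, norms and the inner product $(\cdot,\cdot)$ refer to this measure. Put
$$G_r=(-\Delta+r)^{-1},\qquad a(\lambda)=-3\lambda G_1(0)+6\lambda^2\int G_1^3 .$$
The renormalised lattice measure is proportional to
$$\exp\Big(-\int\big[\tfrac12\varphi(-\Delta\varphi)+\tfrac\lambda4\varphi^4+\tfrac12(m^2+a(\lambda))\varphi^2-h\varphi\big]\Big)\,d\varphi. \tag{1}$$

Let $\mathsf t_x$ be the trilinear tent functions of the lattice. A compactly supported measure or integrable function $\omega$ is discretised as $\omega^\varepsilon(x)=\varepsilon^{-3}\int\mathsf t_x\,d\omega$, and we set $\varphi(\omega)=(\varphi,\omega^\varepsilon)$.

Fix any $\lambda>0$. Take $\varepsilon_n\to0$ and bounded real sequences $m_n^2,h_n$. Either $L_n=L$ is fixed and spacetime $\mathbb M$ is the torus, or $L_n\to\infty$ and $\mathbb M=\mathbb R^3$. A **$\Phi^4_3$ field** is a limit in law of $(\varphi(f))_{f\in C_c^\infty(\mathbb M)}$ along such a sequence for which
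$$\sup_n\mathbb E\Big(L_n^{-3}\int\varphi\Big)^2<\infty. \tag{2}$$

Condition (2) is the standard a priori bound of the construction. For $h=0$ it holds for all $\lambda$ and $m^2$, and the limits are non-Gaussian [GH]. For $h\ne0$ and $\varepsilon_n\to0$ fast enough, it follows from convergence on a fixed torus and the volume-uniform pressure bounds [Pa, SS, BGu].

By (3) below, the limit field extends to compactly supported $f\in H^{-1}$. For a closed set $A$ define
$$\mathcal F_A=\sigma\big(\varphi(f):f\in H^{-1}\text{ with compact support in }A\big).$$
This contains only the field on $A$ itself, with no information from a neighbourhood.

To define the **plus phase**, fix $(\varepsilon_n,L_n,m_n^2)$ and $h_j\downarrow0$ such that each $h_j$ gives a $\Phi^4_3$ field, with law $\nu_j$. Then $\nu_+=\lim_j\nu_j$ exists by FKG monotonicity. The minus phase is its image under $\varphi\mapsto-\varphi$.

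**Theorem 1.** *Let $\varphi$ be a $\Phi^4_3$ field. Let $A,B$ be closed sets with $A\cup B=\mathbb M$, and put $\Sigma=A\cap B$. Then $\mathcal F_A$ and $\mathcal F_B$ are conditionally independent given $\mathcal F_\Sigma$ in each of the following cases.*

*(a) $A$ or $B$ is compact. This is automatic on the torus.*

*(b) $\mathbb M=\mathbb R^3$ and $\sup_n\int\operatorname{Cov}(\varphi_0,\varphi_x)\,dx<\infty$. This covers every $h\neq0$ and the whole high-temperature phase.*

*(c) $\mathbb M=\mathbb R^3$ and $\varphi$ is the plus or minus phase, for any $\lambda$ and $m^2$, including the critical point.*

Equivalently, for bounded observables $F$ in $A$ and $F'$ in $B$,
$$\mathbb E[FF']=\int Z_A(F\mid\eta)\,Z_B(F'\mid\eta)\,\nu_\Sigma(d\eta).$$
Here $\nu_\Sigma$ is the law of the field on $\Sigma$, and $Z_A,Z_B$ are the conditional expectations given that field. The cut may have corners or be fractal.

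**Corollary 2.** *In cases (b) and (c):*

*(i) Nelson's Markov property holds for every open subset of $\mathbb R^3$, also when formulated with germ $\sigma$-algebras.*

*(ii) The Osterwalder–Schrader Hilbert space is $L^2(\mathcal F_{\{x_1=0\}})$. The vacuum is cyclic for the time-zero fields, and $e^{-tH}$ is a Markov semigroup on this space.*

At small coupling the field is known to be Euclidean invariant and clustering [FO, DHYZ]. Part (i) therefore supplies the missing axiom in Nelson's scheme.

We work in flat space with normalised amplitudes. We do not construct a Segal functor on curved cobordisms, nor describe $\nu_\Sigma$ explicitly, as [BG] do for their cuts.

### 1.3 Method

We observe the lattice field on the cut through Gaussian noise, and prove two facts uniformly in $\varepsilon$.

1. A sufficiently accurate noisy observation is almost as informative as an exact one (Sections 3 and 4). The key is a nonperturbative path-sum bound on the propagator in an arbitrary nonnegative potential.
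2. A noisy observation of a surface carries no information beyond the continuum field on that surface (Section 5).

Noisy observation is Eldan's stochastic localisation [El, EM]. Bauerschmidt and Dagallier [BD] combined it with (I2) and (I5) below to prove log-Sobolev inequalities. Our treatment of (c) adapts Föllmer's monotonicity argument [Fö].

## 2. Lattice preliminaries

Constants $C$ do not depend on $n$. Lattice Sobolev norms are $\|g\|^2_{H^{\pm1}}=(g,(1-\Delta)^{\pm1}g)$.

The substitution $x\to Mx$, $\varphi\to M^{-1/2}\varphi$ replaces $(\varepsilon,L,\lambda)$ by $(M\varepsilon,ML,\lambda/M)$. The mass coefficient becomes $1+a(\lambda/M)-\rho$, where
$$M^2\rho=M^2-m^2+3\lambda(G_1-G_{M^2})(0)-6\lambda^2\int(G_1^3-G_{M^2}^3).$$
Since $0\le G_1-G_{M^2}\le CM$ and $\|G_1\|_2\le C$, we have $\rho=1+O(1/M)$. So, without loss of generality:

*$\lambda$ is below a small absolute constant, $L\ge10$, $h\ge0$, and the mass coefficient is $1+a(\lambda)-\rho$ with $0\le\rho\le2$.*

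This is only a choice of units. All phases still occur as $\rho$ varies.

### 2.1 Quoted results

For $V:\Lambda\to\mathbb R$, let $S^V(x,y)$ be the two-point function of the zero-field model with mass coefficient $1+a(\lambda)+V(x)$. Write $S=S^0$. We use the following published facts.

* **(I1)** [Si] The FKG inequality holds in any external field, and the measure increases stochastically with the field. For nonnegative fields, two-point functions increase with the field and decrease with $V$. The magnetisation is concave in $h\ge0$ (GHS).
* **(I2)** [DSS; BD, §2] With potential $V$ and any site-dependent external field, of either sign, $0\le\operatorname{Cov}(\varphi_x,\varphi_y)\le S^V(x,y)$.
* **(I3)** [BFS1] At zero field, with potential $V$, the fourth cumulant satisfies $0\le-u_4(x_1,\dots,x_4)\le6\lambda\int\prod_iS^V(x_i,z)\,dz$.
* **(I4)** [FSS] For constant potential and field, the Fourier transform of the two-point function at $k\ne0$ is at most $1/\omega(k)$, where $\omega$ is the symbol of $-\Delta$.
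* **(I5)** [BFS2; BD, §4] For $\lambda$ below an absolute constant, $\|S-G_1\|_1+\|S-G_1\|_\infty\le1$, uniformly in $\varepsilon$ and $L$.

GHS gives $\int\operatorname{Cov}(\varphi_0,\varphi_x)dx\le\mathbb E\varphi_0/h$, which is the assertion about $h\ne0$ in (b).

Recall that $G_r(x)\le Ce^{-c\sqrt r|x|}/(|x|+\varepsilon)$ for $1\le r\le\varepsilon^{-2}$. Thus (I5) gives
$$S(x)\le1+\frac C{|x|+\varepsilon},\qquad\|S\|_1\le2,\qquad\|S\|_2\le C,\qquad\int S^3(x)\min(1,|x|)\,dx\le C.$$
From (I4) and (2),
$$\mathbb E(\varphi,g)^2\le C\Big(\sup_{|k|\le1}|\hat g(k)|^2+\|g\|_{H^{-1}}^2\Big). \tag{3}$$
For $g$ supported in a fixed ball, the right side is at most a constant times $\|g\|^2_{H^{-1}}$.

### 2.2 Noisy observations

For $V\ge0$ let
$$Y^V=V\varphi+\sqrt V\,N,$$
where $N$ is independent lattice white noise, of variance $\varepsilon^{-3}$ per site. By Bayes' formula, the law of $\varphi$ given $Y^V$ is the model with potential $V-\rho$ and field $h+Y^V$. We write $\mathbb E^V$ and $\operatorname{Cov}^V$ for this conditional law.

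For $W\ge0$, realise $Y^{V+tW}$ by adding $tW\varphi+\sqrt W\,\mathsf B_t$ to $Y^V$, with $\mathsf B$ a Brownian motion. Itô's formula gives the standard identity
$$\frac d{dt}\mathbb E\operatorname{Cov}^{V+tW}(F,F')=-\mathbb E\int W(z)\operatorname{Cov}^{V+tW}(F,\varphi_z)\operatorname{Cov}^{V+tW}(F',\varphi_z)\,dz. \tag{4}$$

A **monotone observable** is $F=\Phi(\varphi(f_1),\dots,\varphi(f_p))$, where $0\le f_i\in C_c^\infty$ and $\Phi:\mathbb R^p\to[0,1]$ is smooth with $0\le\partial_i\Phi\le1$. Put $f=\sum f_i$. Then both $F$ and $\varphi(f)-F$ are increasing in $\varphi$. For $K\subset\Lambda$ define
$$e(V)=\mathbb E\operatorname{Var}(F\mid Y^V),\qquad e(V,K)=\mathbb E\operatorname{Var}(F\mid Y^V,\varphi|_K),\qquad\gamma(z)=\operatorname{Cov}(\varphi(f),\varphi_z).$$
If $\{W>0\}=K$, martingale convergence gives $e(V+tW)\downarrow e(V,K)$ as $t\to\infty$.

**Lemma 3.** *(i) For real $V$ and $W\ge0$, we have $S^V\le S^{V+W}+S^{V+W}WS^V$ entrywise.*

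*(ii) For $V\ge0$, we have $0\le\operatorname{Cov}^V(F,\varphi_z)\le C_F(S^V1)(z)$ and $\mathbb E\operatorname{Cov}^V(F,\varphi_z)\le\gamma(z)$.*

*Proof.* (i) Observe the zero-field model with potential $V$ through $Y=Y^W$, and let $u_x=\mathbb E[\varphi_x\mid Y]$. By (I2),
$$S^V(x,y)\le S^{V+W}(x,y)+\mathbb E[u_x\varphi_y].$$
The gradient of $u_x$ in $Y$ is the conditional covariance. So by (I2), $(S^{V+W}Y)(x)-u_x$ is increasing in $Y$. By FKG,
$$\mathbb E[u_x\varphi_y]\le\mathbb E[(S^{V+W}Y)(x)\varphi_y]=(S^{V+W}WS^V)(x,y).$$

(ii) By FKG, (I2), part (i) and (I1),
$$0\le\operatorname{Cov}^V(F,\varphi_\cdot)\le\operatorname{Cov}^V(\varphi(f),\varphi_\cdot)\le S^{V-\rho}f^\varepsilon\le S^V(f^\varepsilon+\rho S^{-\rho}f^\varepsilon).$$
Also $S^{-\rho}f^\varepsilon\le Sf^\varepsilon+\rho SS^{-\rho}f^\varepsilon$. By (I1) and (3),
$$(SS^{-\rho}f^\varepsilon)(x)\le\mathbb E[(\varphi,S(x-\cdot))\varphi(f)]\le C_F.$$
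This proves the first bound. The second holds because $\mathbb E\operatorname{Cov}^{tV}(\varphi(f),\varphi_z)$ decreases in $t$, by (4) and FKG. ∎

## 3. A path-sum bound in an arbitrary potential

Define
$$\mathcal Lg(x)=\Delta g(x)+6\lambda^2\int S(x-z)^3\big(g(z)-g(x)\big)\,dz.$$
It generates a process $X$ which is the sum of a simple random walk and an independent jump process. For $V\ge0$ put
$$H_V=-\mathcal L+\tfrac12+V,\qquad\tau_V=H_V^{-1}1.$$
Then $\tau_V(x)=E_x\zeta\in(0,2]$, where $\zeta$ is the lifetime of $X$ killed at rate $\frac12+V$.

**Proposition 4.** *For every $V\ge0$, we have $S^V1\le2\tau_V^{3/4}$.*

*Proof.* **Step 1: a subsolution inequality.** Integration by parts in $\varphi_x$ gives
$$\big(-\Delta_x+1+V(x)+a(\lambda)+3\lambda S^V(x,x)\big)S^V(x,y)+\lambda u_4(x,x,x,y)=\delta_y(x).$$
Put
$$P(x)=3\lambda\big(S(0)-S^V(x,x)\big)\ge0,\qquad b=3\lambda(G_1-S)(0)+6\lambda^2\int(S^3-G_1^3).$$
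By (I3) and $S^V\le S$, we get $(-\mathcal L+1+V-P-b)S^V\le\delta$ entrywise. By (I5), $|b|\le C\lambda\le\frac12$. Hence
$$S^V\le H_V^{-1}+H_V^{-1}PS^V.$$

Let $\kappa(V)=\|H_V^{-1}P\|_\infty$ and $I_s=\int_0^sP(X_u)\,du$. If $\kappa(V)\le\frac18$, iteration and the Feynman–Kac formula give, for $g\ge0$,
$$S^Vg(x)\le E_x\int_0^\zeta e^{I_s}g(X_s)\,ds. \tag{5}$$
Summing the corresponding geometric series also gives
$$E_xe^{2I_\zeta}\le2,\qquad E_x\int_0^\zeta e^{4I_s}ds\le4. \tag{6}$$

**Step 2: an occupation bound.** Let $\zeta_0\ge\zeta$ be the ringing time of the rate-$\frac12$ clock, and put
$$\Xi=\max_z\int_0^{\zeta_0}S(z-X_s)\,ds.$$
We claim that $E_x\Xi^2\le C$.

The transition density of $X$ is at most $C(1+s^{-3/2})$. Indeed, the simple walk obeys this bound, and convolution with a probability measure preserves it.

For dyadic $\delta\in[\varepsilon,1]$, partition $\Lambda$ into boxes $Q$ of side comparable to $\delta$. Let $\ell(Q)$ be the time spent in $Q$ before $\zeta_0$. The density bound gives $\sup_xE_x\ell(Q)\le C\delta^2$. The Markov property then gives $E_x\ell(Q)^3\le C\delta^4E_x\ell(Q)$. Summing over $Q$, we find $\|\max_Q\ell(Q)\|_{L^3}\le C\delta^{4/3}$. Finally,
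$$\Xi\le C\zeta_0+C\sum_\delta\delta^{-1}\max_Q\ell(Q),$$
and $\sum_\delta\delta^{1/3}\le C$. This proves the claim.

**Step 3: closing the estimate.** Suppose $\kappa(V)\le\frac18$. By Lemma 3(i) and (5),
$$P(y)\le3\lambda\,(S^VVS)(y,y)\le3\lambda E_y\int_0^\zeta e^{I_s}V(X_s)S(X_s-y)\,ds\le3\lambda E_y\big[e^{I_\zeta}S(X_\zeta-y)\big].$$
The last inequality holds because $V$ is at most the killing rate. Apply this at $y=X_s$ and use the Markov property:
$$H_V^{-1}P(x)=E_x\int_0^\zeta P(X_s)\,ds\le3\lambda E_x\Big[e^{I_\zeta}\int_0^\zeta S(X_\zeta-X_s)\,ds\Big]\le3\lambda E_x[e^{I_\zeta}\Xi].$$
By (6) and Step 2, this is at most $C\lambda\le\frac1{16}$.

The function $t\mapsto\kappa(tV)$ is continuous, vanishes at $0$, and never lies in $(\frac1{16},\frac18]$. So $\kappa(V)\le\frac1{16}$ for every $V\ge0$. Hölder's inequality in (5), together with (6), gives $S^V1\le4^{1/4}\tau_V^{3/4}$. ∎

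## 4. From noisy to exact observation

Write $\mathcal E_V(g)=(g,H_Vg)$. The bound on $\int S^3\min(1,|x|)$ gives
$$\tfrac12\|g\|_{H^1}^2\le\mathcal E_0(g)\le C\|g\|_{H^1}^2.$$
It also gives $\|\mathcal L\chi\|_1\le C$ for a smooth cutoff $\chi$ of a unit cube $Q$. Testing against $\chi$ shows that
$$0\le\tau\le2\ \text{ and }\ 0\le q\le1+\mathcal L\tau\quad\Longrightarrow\quad\int_Qq\le C. \tag{7}$$

Partition $\Lambda$ into cubes $Q$ of side comparable to $1$. Let $\mathcal N(K)$ be the number of them that meet $K$.

**Proposition 5.** *Let $F$ be a monotone observable, $V\ge0$ and $K\subset\Lambda$. For every $g$ that equals $\tau_V$ on $K$,*
$$e(V)-e(V,K)\le C_F\,\mathcal N(K)^{1/2}\,\mathcal E_V(g)^{1/2}. \tag{8}$$
*Moreover,*
$$e(V)-e(V,K)\le C_F\sum_{Q\cap K\ne\emptyset}\big(\max_Q\gamma\big)^{2/3}. \tag{9}$$

*Proof.* Let $\tau_*$ vanish on $K$ and solve $H_V\tau_*=1$ off $K$. Then $0\le\tau_*\le\tau_V$. The function $q=1-H_V\tau_*$ vanishes off $K$ and is at least $1$ on $K$. By (7), $\int_Qq\le C$.

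We increase the observation in the direction $W=q/\tau_V$. Direct substitution gives
$$\tau_{V+tW}=\frac{\tau_V+t\tau_*}{1+t}.$$
At $z\in K$ this equals $u=\tau_V(z)/(1+t)$. Lemma 3(ii) and Proposition 4 give
$$\mathbb E\big[\operatorname{Cov}^{V+tW}(F,\varphi_z)^2\big]\le C_F\min\big(u^{3/2},u^{3/4}\gamma(z)\big).$$
Integrate (4) over $t$, using $W(z)\,dt=q(z)u^{-2}|du|$:
$$e(V)-e(V,K)\le C_F\int q(z)\int_0^{\tau_V(z)}\min\big(u^{-1/2},u^{-5/4}\gamma(z)\big)\,du\,dz\le C_F\int q\,\min\big(\tau_V^{1/2},\gamma^{2/3}\big).$$
This proves (9).

Since $H_V(\tau_V-\tau_*)=q$, we have $\int q\tau_V=\mathcal E_V(\tau_V-\tau_*)$. By the Dirichlet principle this is at most $\mathcal E_V(g)$. Cauchy–Schwarz now gives (8). ∎

The next lemma controls information from infinity. It is the only place where (b) or (c) is used. Let $K_r=\{x\in\Lambda:r\le|x|\le r+1\}$.

**Lemma 6.** *In cases (b) and (c), the field has an approximating lattice sequence with the following property. For every monotone $F$, $\eta>0$ and $r_0$, there are $r\ge r_0$ and a subsequence along which*
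$$e(V,K)-e(V,K\cup K_r)\le\eta\qquad\text{for all }V\ge0\text{ and }K\subset\Lambda.$$

*Proof.* It suffices to treat $K=\emptyset$, since we may then replace $V$ by $V+t1_K$ and let $t\to\infty$.

In case (b), $\sum_Q\max_Q\gamma\le C_F$. Hence the numbers $a_r=\sum_{Q\cap K_r\ne\emptyset}\max_Q\gamma$ have bounded sum over integers $r$. By (9) and Hölder's inequality,
$$e(V)-e(V,K_r)\le C_F(ra_r)^{2/3}.$$
Since $\sum1/r$ diverges, $\min_{r_0\le r\le r_1}ra_r$ is as small as we like, uniformly in $n$, once $r_1$ is large. Pass to a subsequence on which the minimising $r$ is constant.

In case (c), choose $n_j\to\infty$ so fast that the lattice measures with parameters $(n_j,h_j)$ converge to $\nu_+$. They satisfy (2) by (I1).

For $i<j$, couple the measures with fields $h_j$ and $h_i$ on the same lattice monotonically, and use the same observation noise. The two values of $F$ are then ordered, and so are the two values of $\mathbb E^VF$. Since $e(V)=\mathbb EF^2-\mathbb E(\mathbb E^VF)^2$, it follows that
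$$\sup_V|e_{h_i}(V)-e_{h_j}(V)|\le2(\mathbb E_{h_i}F-\mathbb E_{h_j}F).$$
By taking limits in $V$, the same bound holds for $e(V,K_r)$. Along $n_j$, the right side tends to $2(\nu_i(F)-\nu_+(F))$, which is small for large $i$. Fix such an $i$ and apply case (b) to the sequence $(n_j,h_i)_j$. ∎

## 5. Noisy observation of a surface passes to the limit

Call a compactly supported positive measure $\mu$ a **surface measure** if every ball of radius $r$ has mass at most $C_\mu r^2$. In this section $V=\mu^\varepsilon$, and constants may depend on $\mu$.

Summing over dyadic annuli gives, for $1\le R\le\varepsilon^{-2}$,
$$\sup_x\int G_R(x-y)^pV(y)\,dy\le CR^{p/2-1}\qquad(p=1,\tfrac32). \tag{10}$$
Let $\theta_\delta$ be a smooth mollifier at scale $\delta\ge\varepsilon$, normalised on the lattice. Comparison of Fourier multipliers, followed by Schur's test, gives
$$\|\xi V-\theta_\delta*(\xi V)\|_{H^{-1}}^2\le C\big(\xi V,G_{\delta^{-2}}(\xi V)\big)\le C\delta\int\xi^2V. \tag{11}$$

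The same test in the continuum shows that $\xi\mu\in H^{-1}$ for $\xi\in L^2(\mu)$, and that the trace map $H^1\to L^2(\mu)$ is bounded. From (3) and (11) we obtain:

**(T)** If $\int\xi_n^2V$ is bounded and $\xi_nV\to\xi\mu$ weakly as measures, then $(\varphi,\xi_nV)\to\varphi(\xi\mu)$ in law, jointly with the field.

**Proposition 7.** *Let $F$ be a monotone observable and $\mu$ a surface measure. Put $\mathcal C_\mu=\sigma(\varphi(\xi\mu):\xi\in L^2(\mu))$ for the continuum field. Then*
$$\liminf_ne(\mu^{\varepsilon_n})\ge\mathbb E\operatorname{Var}(F\mid\mathcal C_\mu).$$

*Proof.* We use an auxiliary observation of the whole lattice, with independent noise. For a constant $r\ge0$, write
$$S_r=S^{V\equiv r},\qquad u^r=\mathbb E^{\rho+r}\varphi,\qquad\Gamma_r(x)=\mathbb E\operatorname{Cov}^{\rho+r}(\varphi_0,\varphi_x).$$

**Step 1: bulk estimates.** We have
$$\partial_rS_r(x)=-(S_r*S_r)(x)-\tfrac12\int u_4(0,x,z,z)\,dz.$$
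So (I3) gives
$$\partial_rS_r\le-\big(1-3\lambda\|S_r\|_2^2\big)S_r*S_r\le-\tfrac12S_r*S_r. \tag{12}$$
Integrating over $x$ gives $\|S_r\|_1\le2/(1+r)$. Together with (I4), this yields
$$\hat S_r\le\frac3{\omega+1+r},\qquad\|S_r\|_2^2\le C(1+r)^{-1/2}. \tag{13}$$

By (I2), both functions $(S*Y^\rho)(x)\pm u^0_x$ are increasing in $Y^\rho$. Hence FKG and (3) give $\operatorname{Var}u^0_x\le\operatorname{Var}(S*Y^\rho)(x)\le C$. With (2), we get $\mathbb E(u_x^0)^2\le C$. By (I1),
$$S(x)-\Gamma_0(x)\le\mathbb E[\varphi_0\varphi_x]-\Gamma_0(x)=\mathbb E[u^0_0u^0_x]\le C.$$
Next, (4) and (I2) give $-\partial_r\Gamma_r\le S_r*S_r$. By (12) and (13),
$$\partial_r(S_r-\Gamma_r)\le3\lambda\|S_r\|_2^4\le C/(1+r).$$
Therefore
$$\mathbb E(u_x^R)^2\le C(1+R),\qquad0\le S_R-\Gamma_R\le C\log(2+R). \tag{14}$$

Fix a large $R$, and let $\mathcal G=\sigma(Y^{\rho+R})$ and $\tilde F=\mathbb E[F\mid\mathcal G]$. FKG and (I2) give
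$$\mathbb E(F-\tilde F)^2\le(f^\varepsilon,S_Rf^\varepsilon)\le C_F/R. \tag{15}$$

**Step 2: given $\mathcal G$, the surface observation is nearly Gaussian.** Work in the finite-dimensional Hilbert space $\mathcal H=L^2(V)$. Let $T$ be the operator on $\mathcal H$ with kernel $S_R(x-y)$. By (13), $0\le T\le3G_R$ as quadratic forms on $\mathcal H$.

Apply (10) with $p=1$ to bound the norm. For the trace, use $p=\frac32$ and the inequality $3abc\le(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}$. The result is
$$\|T\|+\operatorname{tr}T^3\le CR^{-1/2}.$$

Let $Y_t=t\varphi+\mathsf B_t$, where $\mathsf B$ is standard Brownian motion in $\mathcal H$. Observing $Y_1$ is equivalent to observing $Y^V$. Let $a_t$ and $M_t$ be the conditional mean and covariance operator of $\varphi\in\mathcal H$ given $\mathcal G$ and $Y_t$.

By (I2), $0\le M_t(x,y)\le T(x,y)$. By (4), $\mathbb EM_t\ge\Gamma_R-T^2$ entrywise for $t\le1$. Use the entrywise inequality $(T-M_t)(x,y)^2\le T(x,y)\,(T-M_t)(x,y)$ and (14):
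$$\mathbb E\|M_t-T\|_{HS}^2\le\|S_R-\Gamma_R\|_\infty\|T\|\int V+\operatorname{tr}T^3\le CR^{-1/2}\log(2+R).$$

Compare with the model in which $\varphi$, given $\mathcal G$, is Gaussian with mean $u^R$ and covariance $T$. Its filter $b_t$ solves
$$db_t=T_t(dY_t-b_t\,dt),\qquad b_0=u^R,\qquad T_t=T(1+tT)^{-1}.$$
Note that $\|T_t-T\|_{HS}^2\le\operatorname{tr}T^4$. Under the true law, with innovation Brownian motion $\mathsf W$,
$$d(a_t-b_t)=(M_t-T_t)\,d\mathsf W_t-T_t(a_t-b_t)\,dt.$$
Since $T_t\ge0$, Itô's formula gives $\mathbb E\|a_t-b_t\|^2\le CR^{-1/2}\log(2+R)$ for $t\le1$.

By Girsanov's theorem, the relative entropy of the two observation laws is $\frac12\int_0^1\mathbb E\|a_t-b_t\|^2dt$. This is the mismatched estimation formula; compare [Ve]. Put
$$w=(1+T)^{-1/2}u^R,\qquad Y'=(1+T)^{-1/2}Y_1,$$
and let $N$ be an independent standard Gaussian vector in $\mathcal H$. By Pinsker's inequality,
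$$d_{TV}\big((\tilde F,Y'),(\tilde F,w+N)\big)\to0\quad\text{as }R\to\infty, \tag{16}$$
uniformly over $\varepsilon\le R^{-1/2}$.

**Step 3: finitely many coordinates suffice.** By (14), $\mathbb E\|w\|^2\le C_R$. Let $\Pi$ be the spectral projection of $\mathbb E[w\otimes w]$ onto the eigenvalues greater than $\delta$. Its rank is at most $C_R/\delta$.

Let $J$ be $\mathcal G$-measurable with $|J|\le1_{\{\|w\|\le\ell\}}$. Consider the function
$$y\mapsto\mathbb E\Big[J\big(e^{(w,y)-\|w\|^2/2}-e^{(\Pi w,y)-\|\Pi w\|^2/2}\big)\Big].$$
Let $(J',w')$ be an independent copy of $(J,w)$. The squared norm of this function in Gaussian $L^2$ is
$$\mathbb E\big[JJ'\big(e^{(w,w')}-e^{(\Pi w,\Pi w')}\big)\big]\le e^{\ell^2}\,\mathbb E\big|((1-\Pi)w,w')\big|\le e^{\ell^2}(\delta C_R)^{1/2}.$$
Take $J=1_{\{\|w\|\le\ell\}}$ and $J=\tilde F1_{\{\|w\|\le\ell\}}$. Choose first $\ell$ large and then $\delta$ small. It follows that
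$$\mathbb E\big(\tilde F-\Theta(w+N)\big)^2-\mathbb E\big(\tilde F-\Theta(\Pi w+N)\big)^2$$
is arbitrarily small, uniformly in $n$ and in measurable $\Theta:\mathcal H\to[0,1]$.

Choose $\Theta$ with $\Theta(Y')=\mathbb E[F\mid Y_1]$. Averaging $\Theta(\Pi w+N)$ over $(1-\Pi)N$ lowers the second mean square and leaves a function of $\Pi(w+N)$. Now use (15) and (16) at both ends of this comparison. For any $\eta>0$, suitable $R,\ell,\delta$ give
$$e(V)\ge\mathbb E\operatorname{Var}(F\mid\Pi Y')-\eta\qquad\text{for all large }n.$$

**Step 4: the limit.** Let $\xi_{n,1},\dots,\xi_{n,d}$ be an orthonormal basis of $(1+T)^{-1/2}\operatorname{ran}\Pi$. The dimension $d$ is bounded in $n$. Observing $\Pi Y'$ means observing the numbers $(\varphi,\xi_{n,i}V)+N_i$, with independent standard Gaussians $N_i$.

Every subsequence has a further subsequence along which $d$ is constant and $\xi_{n,i}V$ converges weakly. By Cauchy–Schwarz, the limit is $\xi_i\mu$ with $\xi_i\in L^2(\mu)$. So (T) applies.

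Let $p_n$ be the density of the observed vector, and let $q_n$ be this density weighted by $F$. Both are Gaussian convolutions, so both converge pointwise. Also $p_n$ converges in $L^1$ and $0\le q_n^2/p_n\le p_n$. Hence
$$\mathbb E\operatorname{Var}(F\mid\Pi Y')=\mathbb EF^2-\int q_n^2/p_n$$
converges to $\mathbb E\operatorname{Var}(F\mid(\varphi(\xi_i\mu)+N_i)_i)$. This is at least $\mathbb E\operatorname{Var}(F\mid\mathcal C_\mu)$. ∎

## 6. Proof of Theorem 1

Let $U=\mathbb M\setminus B$. Then $\overline U\subset A$ and $\partial U\subset\Sigma$. In case (a) we may assume that $A$ is compact, so that $U$ is bounded.

### 6.1 Every boundary carries enough surface measures

**Lemma 8.** *There are surface measures $\mu_1\le\mu_2\le\cdots$ on $\partial U$ with the following property. If $w\in H^1$ has zero trace in every $L^2(\mu_k)$, then $w1_U\in H^1$.*

*Proof.* Take a small closed box with rational coordinates, and a coordinate direction. Send each point of the base of the box to the first point of $\partial U$ above it in the box, when there is one. The image of planar Lebesgue measure gives mass at most $\pi r^2$ to a ball of radius $r$. There are countably many such measures. Let $\mu_k$ be the sum of the first $k$.

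Approximate $w$ in $H^1$ by smooth functions with summable errors. They converge in $H^1$ on almost every coordinate line. So the traces of $w$ agree with its continuous representatives on these lines.

On each line, the selected first points are dense in the intersection of the line with $\partial U$. Thus on almost every coordinate line, $w$ vanishes on $\partial U$. On such a line, $w1_U$ is in $H^1$ with derivative $w'1_U$. Fubini's theorem finishes the proof. ∎

Define three $\sigma$-algebras for the continuum field:

* $\mathcal A$ is generated by $\varphi(f)$ with $f\in C_c^\infty(U)$.
* $\mathcal B$ is generated by $\varphi(g)$ with $g$ bounded, compactly supported and zero on $U$.
* $\mathcal C=\bigvee_k\mathcal C_{\mu_k}$.

### 6.2 $\mathcal A$ and $\mathcal B$ are conditionally independent given $\mathcal C$

Monotone observables with test functions supported in $U$ span a dense subspace of $L^2(\mathcal A)$. Fix one such $F$.

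Let $\Psi$ be a bounded Lipschitz function of finitely many generators $\varphi(g_i)$ of $\mathcal B$ and finitely many variables $\varphi(\xi_i\mu_j)$, with $j$ fixed and $\xi_i$ smooth. Such $\Psi$ are dense in $L^2(\mathcal B\vee\mathcal C)$. It suffices to prove
$$\mathbb E(F-\Psi)^2\ge\mathbb E\operatorname{Var}(F\mid\mathcal C), \tag{17}$$
since this implies $\mathbb E[F\mid\mathcal B\vee\mathcal C]=\mathbb E[F\mid\mathcal C]$. Fix $\eta>0$.

**Step 1: localisation.** In cases (b) and (c), choose a shell $K'=K_r$ by Lemma 6, with $r$ large enough to enclose the supports of the $f_i$. Let $O$ be the ball of radius $r+2$. In case (a), put $K'=\emptyset$ and let $O$ be a ball containing the unit neighbourhood of $U$.

Choose a smooth cutoff $0\le\chi\le1$ equal to $1$ on $O$. Choose an open ball $O'$ containing $\operatorname{supp}\chi$ and $\operatorname{supp}\mu_j$. On the torus, take $O=O'=\mathbb M$. Put
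$$\sigma_k=2^k1_{O'}\mu_k,\qquad V_k=\sigma_k^\varepsilon,\qquad\tau_k=\tau_{V_k}.$$

**Step 2: the limit of $\tau_k$.** We have $2-\tau_k=H_0^{-1}(V_k\tau_k)$. Hence
$$J_k:=\int(2-\tau_k)=2\int V_k\tau_k.$$
By (7), this is bounded uniformly in $k$ and $n$.

For $l>k$ we have $H_{V_k}(\tau_k-\tau_l)=(V_l-V_k)\tau_l$. Pairing with $\tau_k$ and with $\tau_k-\tau_l$ gives
$$\mathcal E_{V_k}(\tau_k-\tau_l)+\int(V_l-V_k)\tau_l^2=J_l-J_k. \tag{18}$$

By (11), $\|\tau_k-\theta_\delta*\tau_k\|_{H^1}\le C_k\delta^{1/2}$. So for fixed $k$, the trilinear interpolations of $\chi\tau_k$ are precompact in $H^1$. Pass to a subsequence along which, for every $k$, they converge to some $w_k$ and $J_k$ converges.

The limits of the $J_k$ increase with $k$ and are bounded. By (18), $w_k\to w$ in $H^1$ for some $w\ge0$. Since $V_k-V_{k-1}\ge V_k/2$, (18) also gives
$$\lim_k\limsup_n\int V_k\tau_k^2=0. \tag{19}$$
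Jensen's inequality for the tent functions gives $\int w_k^2\,d\sigma_k\le\limsup_n\int V_k\tau_k^2$. Thus $w$ has zero trace for every $\mu_k$. By Lemma 8,
$$\psi=w\,(1_U-1_{U^c})\in H^1.$$

**Step 3: an exact separating set of small cost.** Choose $k\ge j$ large, then $\beta>0$ small, then a smooth mollification $\psi'$ very close to $\psi$ in $H^1$. Put
$$K=\{x\in\Lambda\cap O:|\psi'(x)|\le\beta\}.$$

Let $w'$ be a sufficiently fine mollification of $(|\psi'|-2\beta)_+$. It vanishes where $|\psi'|\le\beta$. By continuity of truncation in $H^1$, it is as close as we like to $|\psi|=w$. Since $w$ has zero trace, $\int w'^2d\sigma_k$ is also as small as we like.

The lattice function $g=\chi\tau_k-w'$ equals $\tau_k$ on $K$, and
$$\limsup_n\mathcal E_{V_k}(g)\le C\|w_k-w'\|_{H^1}^2+2\limsup_n\int V_k\tau_k^2+2\int w'^2d\sigma_k.$$
Our choices and (19) make the right side arbitrarily small. The number $\mathcal N(K)$ is bounded in terms of $O$ alone. So (8) and Lemma 6 give, for large $n$,
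$$e(V_k,K\cup K')\ge e(V_k)-2\eta. \tag{20}$$

**Step 4: gluing on the graph.** Let $D=\{x\in\Lambda:\psi'(x)>\beta\}$, intersected with $\{|x|<r\}$ in cases (b) and (c). For small $\varepsilon$, the set $K\cup K'$ lies in $D^c$ and contains the outer vertex boundary of $D$.

Given $Y^{V_k}$, the model still has nearest-neighbour interactions. Therefore $\varphi|_D$ and $\varphi|_{D^c}$ are conditionally independent given $Y^{V_k}$ and $\varphi|_{K\cup K'}$.

We now define lattice observables $F'$ and $\Psi'$ by three modifications.

* Replace $f_i$ by $f_i1_{\{\psi'\ge-\beta/2\}}$. Then $F'$ depends only on $\varphi|_{D\cup K}$.
* Replace $g_i$ by $g_i1_{\{\psi'\le\beta/2\}}$. The resulting variables depend only on $\varphi|_{D^c}$.
* Replace $\varphi(\xi_i\mu_j)$ by $\int\xi_i\mu_j^\varepsilon\,Y^{V_k}/V_k$. This equals $(\varphi,\xi_i\mu_j^\varepsilon)$ plus noise of variance $O(2^{-k})$.

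Since $\psi\ge0$ on $U$ and $\psi\le0$ off $U$, the first two modifications affect a set of measure at most $4\|\psi-\psi'\|_2^2/\beta^2$. By (3), the choices in Step 3 can therefore make all three $L^2$ errors at most $\eta$.

The observable $\Psi'$ is a function of $Y^{V_k}$ and $\varphi|_{D^c}$. Hence
$$\begin{aligned}\mathbb E(F'-\Psi')^2&\ge\mathbb E\operatorname{Var}(F'\mid Y^{V_k},\varphi|_{D^c})\\&=\mathbb E\operatorname{Var}(F'\mid Y^{V_k},\varphi|_{K\cup K'})\\&\ge e(V_k)-C\eta,\end{aligned}$$
where the last line uses (20).

Let $n\to\infty$. Use (T) on the left, and Proposition 7 for $\sigma_k$ on the right. Since $\mathcal C_{\sigma_k}\subset\mathcal C$, we obtain (17) up to an error $C_{F,\Psi}\eta$. As $\eta$ is arbitrary, (17) holds.

### 6.3 Passing to $\mathcal F_A$, $\mathcal F_B$ and $\mathcal F_\Sigma$

Let $\mathsf P$ and $\mathsf Q$ be the closed subspaces of $H^{-1}$ spanned by the test functions that generate $\mathcal A\vee\mathcal C$ and $\mathcal B\vee\mathcal C$. Elements of $\mathsf P$ are supported in $A$, and elements of $\mathsf Q$ in $B$. Both spaces are stable under smooth cutoffs.

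An $H^1$ function annihilating $\mathsf P$ vanishes on $U$. One annihilating $\mathsf Q$ vanishes almost everywhere off $U$. The two annihilators are therefore orthogonal in $H^1$, and it follows that $\mathsf P+\mathsf Q=H^{-1}$.

So every compactly supported $g\in H^{-1}$ can be written as $g=g_{\mathsf P}+g_{\mathsf Q}$, with compactly supported parts. If $g$ is supported in $A$, then $g_{\mathsf Q}$ is supported in $\Sigma$. If $g$ is supported in $B$, then $g_{\mathsf P}$ is supported in $\Sigma$. Consequently
$$\mathcal F_A=\mathcal A\vee\mathcal F_\Sigma,\qquad\mathcal F_B=\mathcal B\vee\mathcal F_\Sigma,\qquad\mathcal F_\Sigma=\mathcal C\vee\mathcal A'\vee\mathcal B',$$
for some $\mathcal A'\subset\mathcal A\vee\mathcal C$ and $\mathcal B'\subset\mathcal B\vee\mathcal C$.

By Section 6.2, $\mathcal A\vee\mathcal C$ and $\mathcal B\vee\mathcal C$ are conditionally independent given $\mathcal C$. This persists when we also condition on a sub-$\sigma$-algebra of each. Theorem 1 follows. ∎

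### 6.4 Proof of Corollary 2

(i) For open $U$, apply Theorem 1 to $\overline U$ and $U^c$. For the germ version, apply it to their closed $\delta$-neighbourhoods, whose intersection is the closed $\delta$-neighbourhood of $\partial U$. Then let $\delta\downarrow0$ and use reverse martingale convergence.

(ii) The field inherits from the lattice its invariance under translations and under the reflection $\vartheta$ in the plane $\Sigma=\{x_1=0\}$. An $H^{-1}$ distribution supported in $\Sigma$ has the form $\delta_0\otimes g$. So $\vartheta$ acts trivially on $\mathcal F_\Sigma$, and the time-zero fields generate $\mathcal F_\Sigma$.

For $F,F'\in L^2(\mathcal F_{\{x_1\ge0\}})$, Theorem 1 gives
$$\mathbb E[\overline{\vartheta F}\,F']=\mathbb E\big[\overline{\mathbb E[F\mid\mathcal F_\Sigma]}\ \mathbb E[F'\mid\mathcal F_\Sigma]\big].$$
Thus conditional expectation identifies the Osterwalder–Schrader space with $L^2(\mathcal F_\Sigma)$. Under this identification, $e^{-tH}$ is time translation followed by conditional expectation. It preserves positivity and constants. ∎

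## References

[AH] S. Albeverio, R. Høegh-Krohn, *Uniqueness and the global Markov property for Euclidean fields. The case of trigonometric interactions*, Commun. Math. Phys. 68 (1979).

[AHZ] S. Albeverio, R. Høegh-Krohn, B. Zegarliński, *Uniqueness and global Markov property for Euclidean fields: the case of general polynomial interactions*, Commun. Math. Phys. 123 (1989).

[BD] R. Bauerschmidt, B. Dagallier, *Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures*, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.

[BFS1] D. Brydges, J. Fröhlich, A. Sokal, *The random-walk representation of classical spin systems and correlation inequalities II. The skeleton inequalities*, Commun. Math. Phys. 91 (1983).

[BFS2] D. Brydges, J. Fröhlich, A. Sokal, *A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories*, Commun. Math. Phys. 91 (1983).

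[BG] N. Barashkov, T. S. Gunaratnam, *The Markov property for $\varphi^4_3$ on the cylinder*, arXiv:2506.21466.

[BGu] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).

[CKMW] I. Contreras, S. Kandel, P. Mnev, K. Wernli, *Combinatorial QFT on graphs: first quantization formalism*, arXiv:2308.07801.

[DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, *Ergodicity of infinite volume $\Phi^4_3$ at high temperature*, arXiv:2508.07776.

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023); arXiv:2107.09243.

[El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[EM] A. El Alaoui, A. Montanari, *An information-theoretic view of stochastic localization*, IEEE Trans. Inform. Theory 68 (2022).

[FO] J. Feldman, K. Osterwalder, *The Wightman axioms and the mass gap for weakly coupled $(\varphi^4)_3$ quantum field theories*, Ann. Physics 97 (1976).

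[Fö] H. Föllmer, *On the global Markov property*, in *Quantum Fields – Algebras, Processes*, Springer, 1980.

[FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Commun. Math. Phys. 50 (1976).

[GH] M. Gubinelli, M. Hofmanová, *A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory*, Commun. Math. Phys. 384 (2021).

[Ke] C. Kessler, *Examples of extremal lattice fields without the global Markov property*, Publ. RIMS 21 (1985).

[KMW] S. Kandel, P. Mnev, K. Wernli, *Two-dimensional perturbative scalar QFT and Atiyah–Segal gluing*, Adv. Theor. Math. Phys. 25 (2021).

[Ne] E. Nelson, *Construction of quantum fields from Markoff fields* and *The free Markoff field*, J. Funct. Anal. 12 (1973).

[Pa] Y. M. Park, *Convergence of lattice approximations and infinite volume limit in the $(\lambda\varphi^4-\sigma\varphi^2-\mu\varphi)_3$ field theory*, J. Math. Phys. 18 (1977).

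[Pi] D. Pickrell, *$P(\varphi)_2$ quantum field theories and Segal's axioms*, Commun. Math. Phys. 280 (2008).

[Rö] M. Röckner, *Generalized Markov fields and Dirichlet forms*, Acta Appl. Math. 3 (1985).

[Si] B. Simon, *The $P(\varphi)_2$ Euclidean (Quantum) Field Theory*, Princeton University Press, 1974.

[SS] E. Seiler, B. Simon, *Nelson's symmetry and all that in the Yukawa$_2$ and $(\varphi^4)_3$ field theories*, Ann. Physics 97 (1976).

[Ve] S. Verdú, *Mismatched estimation and relative entropy*, IEEE Trans. Inform. Theory 56 (2010).
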